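\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}

\title{Augmenting graphs and weighted independent sets\\ in graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In graphs of small maximum degree $\Delta$, the best approximation algorithms for the maximum
independent set problem search for augmenting graphs. When the vertices have weights, such a search
performs poorly, and the best known ratios have been those obtained by partitioning the graph:
$\Delta/2$ (Hochbaum, 1983) and $(\Delta+2)/3$ or $\lceil(\Delta+1)/3\rceil$ (Halld\'orsson and Lau, 1997).
We show that augmenting a whole family of independent sets gives a deterministic polynomial-time
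algorithm for the weighted problem with ratio $(\Delta+2)/4+\varepsilon$, for every fixed
$\Delta\ge 3$ and $\varepsilon>0$. In cubic graphs, this lowers the ratio from $3/2$ to
$5/4+\varepsilon$ for weighted independent set and from $4/3$ to $6/5+\varepsilon$ for weighted
vertex cover. The same algorithm has ratio $k/2+\varepsilon$ in $K_{1,k+1}$-free graphs for every
$k\ge 3$.
\end{abstract}

\section{Introduction}

A set of vertices is {\it independent} if no edge joins two of its members. Given a graph with
non-negative weights on its vertices, the {\sc maximum weight independent set} (MWIS) problem
consists in finding an independent set of largest total weight. An algorithm has {\it ratio} $\rho$
if it always returns an independent set with at least $1/\rho$ times this weight. The problem is easy
in graphs of maximum degree~2, but it is APX-hard in graphs of maximum degree~3, even with unit
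weights \cite{BF99}. This raises the question of which ratios can be achieved in polynomial time for a
given maximum degree $\Delta\ge 3$.

In 1983, Hochbaum \cite{Hoc83} obtained the ratio $\Delta/2$ by combining vertex colouring with the
reduction of Nemhauser and Trotter \cite{NT75}. In 1997, Halld\'orsson and Lau \cite{HL97} used
partitions into subgraphs of low degree, which go back to Lov\'asz \cite{Lov66}, to obtain the ratios
$\lceil(\Delta+1)/3\rceil$ and $(\Delta+2)/3$. Semidefinite programming later gave the ratio
$O(\Delta\log\log\Delta/\log\Delta)$ \cite{Hal00,Halp02}, which beats any linear bound, ours included,
once $\Delta$ is sufficiently large. For small degrees, however, we know of no progress since
\cite{HL97}, and for cubic graphs of none since \cite{Hoc83}.

Much more is known for unit weights. Here Berman and F\"urer \cite{BF94} and Berman and Fujito
\cite{BF99} reached the ratio $(\Delta+3)/5+\varepsilon$. Their main tool is the search for small
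{\it augmenting graphs}, i.e. for ways to trade a few vertices of the current solution for a larger
number of new ones. With weights, this tool seems to lose most of its power. Arkin and Hassin
\cite{AH98} showed that, in $K_{1,k+1}$-free graphs, augmenting graphs of bounded size guarantee only
the ratio $k-1+\varepsilon$.

Berman \cite{Ber00} improved the last bound to $(k+1)/2+\varepsilon$ by squaring the weights. Thiery
and Ward \cite{TW23} refined his method, obtaining $1.786$ for $k=3$ and $2.249$ for $k=4$, and
proposed the ratio $k/2$ for all $k\ge4$ as a further goal. Very recently, Wang, Yu and Yu \cite{WYY26}
reached $3/2+\varepsilon$ for $k=3$, while Hajiaghayi and Mittal \cite{HM26} obtained the optimal
asymptotic ratio $(1/4+o(1))k$ as $k\to\infty$ (see also \cite{TZ26} for the special case of set
packing). Since a graph of maximum degree $\Delta$ is $K_{1,\Delta+1}$-free, all these results apply
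to our problem. Still, none of them improves on Hochbaum's ratio for cubic graphs.

In this paper, we prove that MWIS admits the ratio $(\Delta+2)/4+\varepsilon$ for every
$\Delta\ge3$. The first few values are as follows.
\begin{center}
\begin{tabular}{l|cccccc}
$\Delta$ & 3 & 4 & 5 & 6 & 7 & 8\\ \hline
best ratio from \cite{Hoc83,HL97} & $3/2$ & $2$ & $2$ & $8/3$ & $3$ & $3$\\
new ratio (up to $\varepsilon$) & $5/4$ & $3/2$ & $7/4$ & $2$ & $9/4$ & $5/2$
\end{tabular}
\end{center}
More generally, for $3\le k\le\Delta$ we achieve, up to $\varepsilon$, the ratio
$$
\rho(k,\Delta)=\frac{k(\Delta+2)}{2(\Delta+k)}
$$
in $K_{1,k+1}$-free graphs of maximum degree at most $\Delta$. This number equals $(\Delta+2)/4$ when
$k=\Delta$, and it always lies strictly between $1$ and $k/2$.

Our algorithm maintains many independent sets at once and limits the number of them that may contain
any given vertex. A single locally optimal set can be poor because the vertices of an optimal
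solution have many neighbours in it. The limits ensure that this cannot happen on average over the
family. The limits come from a fractional solution, so the family serves to express a scaled
fractional solution as an average of integral ones, as in the work of Carr and Vempala \cite{CV02}.
Balancing the probability that a vertex is chosen against the expected number of its chosen
neighbours is also the basis of the fractional colouring bound of Molloy and Reed \cite{MR02}.

We proceed in three steps. Section~\ref{sec:aug} derives a family of inequalities satisfied by an
independent set with no small augmenting graph. Section~\ref{sec:fam} shows how to choose among these
inequalities when the set is drawn from a family. Section~\ref{sec:alg} presents the algorithm and
its consequences, including one for vertex covers. Some remaining questions are collected in
Section~\ref{sec:con}.

\medskip
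All graphs are finite and simple. In a graph $G=(V,E)$, we write $N(v)$ for the set of neighbours of
a vertex $v$ and $N(X)$ for the union of these sets over $v\in X$. For $A\subseteq V$, we put
$N_A(v)=N(v)\cap A$ and $N_A(X)=N(X)\cap A$, and $G[A]$ is the subgraph induced by $A$. A graph is
{\it $K_{1,k+1}$-free} if no vertex has $k+1$ pairwise non-adjacent neighbours. For vectors
$u,x\in\mathbb{R}^V$, we write $u(X)=\sum_{v\in X}u_v$ and $u\cdot x=\sum_{v\in V} u_vx_v$. A bipartite
graph is written as $(W,B,E)$, and the vertices of its parts $W$ and $B$ are called {\it white} and
{\it black}, respectively. By the {\it AM--GM inequality} we mean that
$\lambda a+(1-\lambda)b\ge a^{\lambda}b^{1-\lambda}$ for $a,b\ge0$ and $0<\lambda<1$.

\section{Augmenting graphs}
\label{sec:aug}

Let $G=(V,E)$ be a graph with non-negative vertex weights $u$, and let $A$ be an independent set.
If $X\subseteq V\setminus A$ is independent, then so is $(A\setminus N(X))\cup X$. The latter set is
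heavier than $A$ exactly when $u(X)>u(N_A(X))$, and in this case the bipartite graph
$G[X\cup N_A(X)]$ is called {\it augmenting} for $A$ (see \cite{HL05} for a survey of the unweighted
notion). We call $A$ {\it $L$-optimal for $u$} if it has no augmenting graph with $|X|\le L$.

The first lemma turns the absence of small augmenting graphs into a way of distributing the weights
of the white vertices. This decomposition, and its proof by unfolding the graph into trees and
averaging over their depth, are due to Wang, Yu and Yu \cite{WYY26}, who treat the case $k=3$. We
include a proof for all $k$.

\begin{lemma}\label{lem:split}
Let $k\ge3$ and $r\ge1$ be integers, and let $H=(W,B,E)$ be a bipartite graph of maximum degree at most
$k$ with non-negative vertex weights $u$. Suppose that $u(X)\le u(N(X))$ for every $X\subseteq B$ with
$|X|\le k^{2r}$. Then there are non-negative numbers $s_a$ $(a\in W)$ and $g_{ab}$ $(a\in W,\ b\in N(a))$
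such that
\begin{enumerate}[(a)]
\item\label{p:a} $s_a+\sum_{b\in N(a)}g_{ab}\le(1+1/r)u_a$ for every $a\in W$;
\item\label{p:b} $u_b\le\sum_{a\in N(b)}(g_{ab}+s_a)-\max_{a\in N(b)}s_a$ for every non-isolated $b\in B$.
\end{enumerate}
\end{lemma}

\begin{proof}
For every edge $ab$ with $a\in W$, define $g^0_{ab}=0$ and
\begin{equation}\label{eq:rec}
g^{t+1}_{ab}=\max\Bigl\{0,\ u_b-\sum_{a'\in N(b)\setminus\{a\}}
\Bigl(u_{a'}-\sum_{b'\in N(a')\setminus\{b\}}g^t_{a'b'}\Bigr)\Bigr\}.
\end{equation}
Put $s^t_a=u_a-\sum_{b\in N(a)}g^t_{ab}$. We claim that $s^t_a\ge0$ for $0\le t\le r$.

Call a walk {\it reduced} if it never traverses the same edge twice in a row. The {\it value} of a walk
ending at $v$ is $u_v$ if $v$ is black and $-u_v$ if $v$ is white. We define sets $T^t_{ab}$ of reduced
walks that begin with $a,b$ and have length at most $2t$. If $g^t_{ab}=0$, then $T^t_{ab}$ is empty.
Otherwise $t\ge 1$, and $T^t_{ab}$ consists of
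\begin{itemize}
\item the walk $(a,b)$ and the walks $(a,b,a')$ with $a'\in N(b)\setminus\{a\}$, and
\item the walks obtained by writing $a,b$ in front of a member of $T^{t-1}_{a'b'}$, where
$a'\in N(b)\setminus\{a\}$ and $b'\in N(a')\setminus\{b\}$.
\end{itemize}
By (\ref{eq:rec}) and induction, the total value of $T^t_{ab}$ is $g^t_{ab}$.

Fix $a\in W$ and $t\le r$, and let $T$ consist of the trivial walk $(a)$ and the members of $T^t_{ab}$
for all $b\in N(a)$. The total value of $T$ is $-s^t_a$. If a walk in $T$ ends at a black vertex, then
$T$ contains the walk obtained by deleting its last edge, as well as all its reduced extensions by one
edge.

Let $m_v$ be the number of walks in $T$ that end at $v$, and consider any edge $a'b'$ with $a'\in W$.
Map each walk in $T$ ending at $b'$ to a walk in $T$ ending at $a'$, by deleting its last edge if this
edge is $a'b'$ and by appending $a'$ otherwise. Two different walks with the same image would have to
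be mapped by different rules, and then the longer of them would end with $b',a',b'$, which is
impossible. Hence the map is injective and $m_{b'}\le m_{a'}$.

For $i\ge1$, let $X_i=\{b'\in B: m_{b'}\ge i\}$. We have just seen that $m_{a'}\ge i$ for all
$a'\in N(X_i)$. Moreover, $|X_i|\le k+k^3+\dots+k^{2r-1}\le k^{2r}$. Therefore
$$
\sum_{b'\in B}m_{b'}u_{b'}=\sum_{i\ge1}u(X_i)\le\sum_{i\ge1}u(N(X_i))\le\sum_{a'\in W}m_{a'}u_{a'}.
$$
So the total value of $T$ is at most $0$, which proves the claim.

Now let
$$
s_a=\frac1r\sum_{t=0}^{r-1}s^t_a\qquad\text{and}\qquad g_{ab}=\frac1r\sum_{t=1}^{r}g^t_{ab}.
$$
Then $s_a+\sum_b g_{ab}=u_a+\frac1r\sum_b g^r_{ab}$, and Property~(\ref{p:a}) follows from $s_a^r\ge0$.
Next, for every edge $ab$, Equation~(\ref{eq:rec}) gives
$$
u_b\le g^{t+1}_{ab}+\sum_{a'\in N(b)\setminus\{a\}}(g^t_{a'b}+s^t_{a'}).
$$
Average this over $t=0,\ldots,r-1$ and note that $\frac1r\sum_{t=0}^{r-1}g^t_{a'b}\le g_{a'b}$.
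Choosing $a\in N(b)$ with $s_a$ largest, we obtain Property~(\ref{p:b}).
\end{proof}

We will use this lemma with a separate multiplier for each vertex. Put
$$
c_1=k\qquad\text{and}\qquad c_j=\frac1{j-1}\quad\text{for }2\le j\le k.
$$
Let $A$ be an independent set in a $K_{1,k+1}$-free graph. We say that non-negative numbers $\beta_a$
$(a\in A)$ and $\gamma_b$ $(b\notin A)$ are {\it admissible for $A$} if
$$
\gamma_b\le c_{|S|}\,\beta(S)\qquad\text{for every $b\notin A$ and every non-empty $S\subseteq N_A(b)$.}
$$

\begin{lemma}\label{lem:ineq}
Let $G$ be a $K_{1,k+1}$-free graph, let $A$ be an independent set that is $k^{2r}$-optimal for $u$,
and let $\beta,\gamma$ be admissible for $A$. Then every independent set $B$ satisfies
$$
\sum_{b\in B\setminus A}\gamma_bu_b\le\Bigl(1+\frac1r\Bigr)k\sum_{a\in A\setminus B}\beta_au_a .
$$
\end{lemma}

\begin{proof}
Let $H$ be the bipartite subgraph of $G$ induced by the white set $A\setminus B$ and the black set
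$B\setminus A$. Its maximum degree is at most $k$, and the neighbourhood in $H$ of a black vertex $b$ is
$N_A(b)$. Thus Lemma~\ref{lem:split} applies to $H$. Let $s$ and $g$ be the numbers it provides.

If a black vertex $b$ is isolated in $H$, then $u_b=0$, as otherwise $b$ alone would form an augmenting
graph. For any other black vertex $b$ and any $y\ge0$, let $S_y=\{a\in N_A(b):s_a>y\}$. By
admissibility,
$$
\gamma_b\Bigl(\sum_{a\in N_A(b)}s_a-\max_{a\in N_A(b)}s_a\Bigr)
=\int_0^\infty\gamma_b\max\{0,|S_y|-1\}\,dy
\le\int_0^\infty\beta(S_y)\,dy=\sum_{a\in N_A(b)}\beta_as_a .
$$
Admissibility also gives $\gamma_b\le k\beta_a$ for $a\in N_A(b)$. Hence Property~(\ref{p:b}) implies
$$
\gamma_bu_b\le\sum_{a\in N_A(b)}\beta_a(kg_{ab}+s_a).
$$
Sum this over the black vertices. A white vertex $a$ has at most $k$ neighbours in $H$, so it
contributes at most $k\beta_a(s_a+\sum_bg_{ab})$ to the right-hand side. Property~(\ref{p:a}) completes
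the proof.
\end{proof}

\section{Families of independent sets}
\label{sec:fam}

Throughout this section, $3\le k\le\Delta$ and $G=(V,E)$ is a $K_{1,k+1}$-free graph of maximum degree
at most $\Delta$. The incidence vector of any independent set satisfies
\begin{equation}\label{eq:frac}
x(N(v))\le k(1-x_v)\qquad\text{for all }v\in V.
\end{equation}
Given a fractional solution $x$ of (\ref{eq:frac}), we consider families of independent sets in which
each vertex $v$ lies in at most a $qx_v$ fraction of the members, where
$$
q=\frac1{\rho(k,\Delta)}=\frac{2(\Delta+k)}{k(\Delta+2)}.
$$
Our aim is to find admissible multipliers such that the average of $\gamma_v$ over the family is large
for {\it every} vertex $v$. Such a bound does not depend on the weights, which is why it can be applied
to the weighted problem. We need two more parameters:
$$
\theta=\begin{cases}2/3&\text{if }k=3,\\ 1&\text{if }k\ge4,\end{cases}
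\qquad\qquad \sigma=(1+\theta)\frac{k-2}{\Delta+k}.
$$
Since $\Delta\ge k$, we have $0<\sigma<1/3$ if $k=3$ and $0<\sigma<1$ if $k\ge4$. In particular,
$\sigma<\theta$. From $1-q=\frac{\Delta(k-2)}{k(\Delta+2)}$ and
$1+\theta-\sigma=(1+\theta)\frac{\Delta+2}{\Delta+k}$ we obtain
\begin{equation}\label{eq:id}
2(1+\theta)(1-q)=\sigma q\Delta\qquad\text{and}\qquad 2(1+\theta)-\theta qk=(1-\sigma)qk .
\end{equation}
Finally, for $t>0$ let $\eta(t)=\theta-\sigma+\sigma/t$, and note that $\eta(t)>0$.

\begin{lemma}\label{lem:scalar}
For every $t>0$ and every $j\in\{1,\ldots,k\}$, we have $c_jt^\sigma+\eta(t)\ge2(1+\theta)/j$.
\end{lemma}

\begin{proof}
Let $\tau=1/3$ if $k=3$ and $\tau=1$ if $k\ge4$, so that $\sigma<\tau$. By the AM--GM inequality,
$\tau-\sigma+\sigma/t\ge\tau t^{-\sigma/\tau}$. A second application of the same inequality gives
$$
c_jt^\sigma+\eta(t)\ \ge\ \theta-\tau+c_jt^\sigma+\tau t^{-\sigma/\tau}
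\ \ge\ \theta-\tau+(1+\tau)c_j^{1/(1+\tau)} .
$$
It remains to compare the last expression with $2(1+\theta)/j$. There are two cases.
\begin{enumerate}
\item $k\ge4$. We need $c_j\ge4/j^2$. For $j=1$ this says that $k\ge4$, and for $j\ge2$ it says that
$(j-2)^2\ge0$.
\item $k=3$. We need $1+4c_j^{3/4}\ge10/j$. For $j=2$ this is an equality. For $j=1$ and $j=3$ it is
equivalent to $27\ge(9/4)^4=6561/256$ and to $1/8\ge(7/12)^4=2401/20736$, respectively, and both of
these hold.\qedhere
\end{enumerate}
\end{proof}

\begin{theorem}\label{thm:rates}
Let $x\in(0,1)^V$ satisfy (\ref{eq:frac}), and put $\beta_v=x_v^\sigma$ for all $v\in V$. To every
independent set $A$ one can assign non-negative numbers $\gamma_v(A)$, $v\in V$, which vanish on $A$, so
that the following statements hold:
\begin{enumerate}[(i)]
\item\label{s:i} The numbers $\beta_a$ $(a\in A)$ and $\gamma_b(A)$ $(b\notin A)$ are admissible for $A$.
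\item\label{s:ii} If $A$ is a random independent set with $\Pr(v\in A)\le qx_v$ for all $v\in V$, then
$$
\mathbb{E}\,\gamma_v(A)\ge kq\beta_v(1-x_v)\qquad\text{for all }v\in V.
$$
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mu_v=k(1-x_v)/\Delta$, and for $v\notin A$ define
$$
\gamma_v(A)=\mu_v^\sigma\max\Bigl\{0,\ 2(1+\theta)-\sum_{a\in N_A(v)}\eta(x_a/\mu_v)\Bigr\}.
$$

For Statement~(\ref{s:i}), let $v\notin A$ and let $S\subseteq N_A(v)$ have size $j\ge1$. Then $j\le k$.
Since $\eta$ is positive, Lemma~\ref{lem:scalar} yields
$$
2(1+\theta)-\sum_{a\in N_A(v)}\eta(x_a/\mu_v)
\le\sum_{a\in S}\Bigl(\frac{2(1+\theta)}{j}-\eta(x_a/\mu_v)\Bigr)
\le c_j\sum_{a\in S}(x_a/\mu_v)^\sigma .
$$
Hence $\gamma_v(A)\le c_j\beta(S)$.

For Statement~(\ref{s:ii}), observe that $N_A(v)$ is empty whenever $v\in A$. Therefore
$$
\mu_v^{-\sigma}\,\mathbb{E}\,\gamma_v(A)\ge
2(1+\theta)\Pr(v\notin A)-\sum_{a\in N(v)}\Pr(a\in A)\,\eta(x_a/\mu_v).
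$$
Here $\Pr(v\notin A)\ge1-qx_v=(1-q)x_v+(1-x_v)$. By (\ref{eq:frac}) and the bound $|N(v)|\le\Delta$, the
last sum is at most
$$
q\sum_{a\in N(v)}\bigl((\theta-\sigma)x_a+\sigma\mu_v\bigr)\le\theta qk(1-x_v).
$$
Using (\ref{eq:id}) and then the AM--GM inequality, we get
\begin{align*}
\mu_v^{-\sigma}\,\mathbb{E}\,\gamma_v(A)
&\ge2(1+\theta)(1-q)x_v+\bigl(2(1+\theta)-\theta qk\bigr)(1-x_v)\\
&=q\Delta\bigl(\sigma x_v+(1-\sigma)\mu_v\bigr)\ \ge\ q\Delta\,x_v^\sigma\mu_v^{1-\sigma}.
\end{align*}
Thus $\mathbb{E}\,\gamma_v(A)\ge q\Delta\mu_vx_v^\sigma=kq\beta_v(1-x_v)$.
\end{proof}

\section{Weighted independent sets in graphs of bounded degree}
\label{sec:alg}

We now turn to the algorithm. Its main step (Section~\ref{sec:round}) either rounds a fractional
solution or separates it from all independent sets by a linear inequality. In Section~\ref{sec:main} we
place this step inside the ellipsoid method. This is the round-or-cut scheme of Carr, Fleischer, Leung
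and Phillips \cite{CFLP00}, which is also used in \cite{HM26}. We keep the notation $q$ and $\sigma$
from Section~\ref{sec:fam}.

\subsection{Augmenting a family of independent sets}
\label{sec:round}

\begin{lemma}\label{lem:round}
Fix integers $k\ge3$ and $r\ge6$, and let $\delta=1/r$. Suppose we are given
\begin{itemize}
\item integers $n\ge1$ and $\Delta$ with $k\le\Delta\le\max\{k,n\}$,
\item a $K_{1,k+1}$-free graph $G=(V,E)$ with at most $n$ vertices and maximum degree at most $\Delta$,
\item integer weights $1\le w_v\le rn$, and
\item a rational vector $x$ satisfying (\ref{eq:frac}) and $\delta/n\le x_v\le1-\delta$ for all $v\in V$.
\end{itemize}
Then, in time polynomial in $n$ and the encoding length of $x$, one can find either an independent set
of weight at least $(1-\sqrt{5\delta})\,q\,(w\cdot x)$, or a non-negative rational vector $h$ and a
rational number $h_0$ such that $h(B)\le h_0<h\cdot x$ for every independent set $B$.
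\end{lemma}

\begin{proof}
Let $M=kr^2n$, and for each vertex $v$ put
$$
z_v=qx_v,\qquad \beta_v=x_v^\sigma,\qquad \Lambda_v=\frac{rw_v}{x_v(1-x_v)},\qquad
\lambda_v=\lceil\Lambda_v/\beta_v\rceil .
$$
Since $q>2/k$, $\beta_v\le1$ and $\Lambda_v\ge r$, we have
\begin{equation}\label{eq:err}
1\le\delta Mz_v\qquad\text{and}\qquad\Lambda_v\le\lambda_v\beta_v\le(1+\delta)\Lambda_v .
\end{equation}
The integers $\lambda_v$ are bounded by a polynomial in $n$. They can be computed exactly by comparing
integer powers of rational numbers, because $\sigma$ is rational with denominator at most
$3(\Delta+k)$.

We maintain independent sets $A_1,\ldots,A_M$, initially empty, such that the number
$$
e_v=\lfloor Mz_v\rfloor-|\{i:v\in A_i\}|
$$
is non-negative for every vertex $v$. The {\it potential} of the family is
$\sum_v\lambda_ve_v(e_v+1)/2$. A {\it move} selects an index $i$ and an independent set
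$X\subseteq V\setminus A_i$ with $|X|\le k^{2r}$ and $e_v\ge1$ for all $v\in X$, and replaces $A_i$ by
$(A_i\setminus N(X))\cup X$. We perform moves that decrease the potential for as long as possible. There
are polynomially many moves to try at each step, and the potential is a non-negative integer bounded by
a polynomial in $n$. So the process ends in polynomial time. From now on, all notation refers to the
final family.

Adding a vertex $v$ to $A_i$ lowers the potential by $\lambda_ve_v$, while removing $v$ from $A_i$
raises it by $\lambda_v(e_v+1)$. It follows that $A_i$ is $k^{2r}$-optimal for the weights
$$
u^i_v=\begin{cases}\lambda_ve_v&\text{if }v\notin A_i,\\ \lambda_v(e_v+1)&\text{if }v\in A_i.\end{cases}
$$
Indeed, a vertex outside $A_i$ with $e_v=0$ has weight $0$ and can be omitted from any augmenting graph.

Choose $A$ uniformly at random from $A_1,\ldots,A_M$. Then $p_v=\Pr(v\in A)$ is at most $z_v=qx_v$. Let
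$B$ be any independent set. Apply Lemma~\ref{lem:ineq} to each $A_i$, with the weights $u^i$ and the
multipliers from Theorem~\ref{thm:rates}, and take the average over $i$. This gives
$$
\sum_{v\in B}\lambda_ve_v\,\mathbb{E}\,\gamma_v(A)\le(1+\delta)k\sum_{v\notin B}\lambda_v\beta_v(e_v+1)p_v .
$$
By Statement~(\ref{s:ii}) of Theorem~\ref{thm:rates} and by (\ref{eq:err}), we conclude that the
incidence vector $\xi$ of every independent set satisfies
\begin{equation}\label{eq:cut}
\sum_{v\in V}\Lambda_ve_v\,q(1-x_v)\,\xi_v\le(1+\delta)^2\sum_{v\in V}\Lambda_v(e_v+1)p_v\,(1-\xi_v).
\end{equation}
This inequality can be written as $h\cdot\xi\le h_0$ with $h\ge0$, and its coefficients are rational
numbers that we can compute. If it fails for $\xi=x$, we return $h$ and $h_0$.

Suppose then that (\ref{eq:cut}) holds for $\xi=x$, and write $\pi_v=p_v/z_v\in[0,1]$. Substituting the
definition of $\Lambda_v$ and dividing by $rq$, we obtain
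$$
\sum_{v}w_ve_v\le(1+\delta)^2\sum_vw_v(e_v+1)\pi_v .
$$
By the definition of $e_v$, we have $e_v\le Mz_v(1-\pi_v)<e_v+1$. Together with the first inequality in
(\ref{eq:err}), this implies
$$
\sum_vw_vz_v(1-\pi_v-\delta)\le(1+\delta)^2\sum_vw_vz_v\,\pi_v(1-\pi_v+\delta)
\le\sum_vw_vz_v\bigl(\pi_v(1-\pi_v)+4\delta\bigr),
$$
where the last step uses $(1+\delta)^2\le1+3\delta$ and $\pi_v(1-\pi_v+\delta)\le1$. Hence
$\sum_vw_vz_v(1-\pi_v)^2\le5\delta\,(w\cdot z)$, and the Cauchy--Schwarz inequality gives
$\sum_vw_vz_v(1-\pi_v)\le\sqrt{5\delta}\,(w\cdot z)$. Therefore
$$
\frac1M\sum_{i=1}^Mw(A_i)=\sum_vw_vz_v\pi_v\ge(1-\sqrt{5\delta})\,q\,(w\cdot x),
$$
and we return the heaviest of the sets $A_i$.
\end{proof}

\subsection{The approximation algorithm}
\label{sec:main}

We use the ellipsoid method in the following form \cite[Theorem~6.4.1]{GLS88}. Let $Q$ be a rational
polytope for which we are given an upper bound on the encoding length of each inequality in some linear
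description. Suppose we also have a {\it separation oracle}, which for a rational point $x$ either
confirms that $x\in Q$ or returns an inequality valid for $Q$ and violated by $x$. Then in
oracle-polynomial time one can find a point of $Q$ or establish that $Q$ is empty.

\begin{theorem}\label{thm:main}
For every $k\ge3$ and $\varepsilon>0$, there is a deterministic polynomial-time algorithm for
{\sc maximum weight independent set} which, on every $K_{1,k+1}$-free graph of maximum degree at most
$\Delta$, where $\Delta\ge k$, has ratio
$$
\frac{k(\Delta+2)}{2(\Delta+k)}+\varepsilon .
$$
\end{theorem}

\begin{proof}
Let the input graph $G$ have $n$ vertices and non-negative rational weights $w$, the largest of which is
$w_{\max}>0$. Since $\rho(k,\Delta)$ increases with $\Delta$, we may take $\Delta$ to be the larger of
$k$ and the maximum degree of $G$. Let $r\ge6$ be an integer to be chosen later and let $\delta=1/r$.

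Replace each weight $w_v$ by $\lfloor rnw_v/w_{\max}\rfloor$ and delete the vertices whose new weight is
$0$. In the original units, the rounding takes at most $\delta w_{\max}$ from any set, so it costs a
factor of at most $1-\delta$ in the guarantee. From now on, $w$ and $w_{\max}$ refer to the new weights,
and $\alpha$ denotes the maximum weight of an independent set. Thus $w_{\max}\le\alpha\le rn^2$.

For $T=1,\ldots,rn^2$, let $Q_T$ be the set of points $\xi$ in the convex hull of the incidence vectors
of independent sets that satisfy $w\cdot\xi\ge T$. As this convex hull has $0/1$ vertices, $Q_T$ can be
described by inequalities of polynomial encoding length. We run the ellipsoid method for $Q_T$ and answer
a query $x$ as follows.
\begin{enumerate}
\item If $x$ violates (\ref{eq:frac}), one of the bounds $0\le x_v\le1$, or the inequality
$w\cdot x\ge T$, then return the violated inequality.
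\item Otherwise, let $U=\{v:(1-\delta)x_v\ge\delta/n\}$, let $x'$ be the restriction of $(1-\delta)x$
to $U$, and apply Lemma~\ref{lem:round} to $G[U]$ and $x'$.
\item If the lemma produces an inequality, then return it, with zero coefficients outside $U$. If it
produces an independent set, then record this set and stop the run for this value of $T$.
\end{enumerate}
The vector $x'$ satisfies (\ref{eq:frac}) in $G[U]$ because $x'\le x$ on $U$, so Lemma~\ref{lem:round}
is applicable. An inequality returned in Step~3 is valid for $Q_T$, and it is violated by $x$ because
its coefficients are non-negative. Until a set is recorded, therefore, our answers are those of a
separation oracle for $Q_T$, and the run takes polynomial time. If the ellipsoid method ends by
outputting a point of $Q_T$, we apply Steps 1--3 to this point as well. No valid inequality is violated by
it, so a set is recorded.

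It follows that a set is recorded whenever $Q_T$ is non-empty, and in particular for $T=\alpha$. In the
last query of that run,
$$
\sum_{v\in U}w_vx'_v\ge(1-\delta)\alpha-\delta w_{\max}\ge(1-2\delta)\alpha .
$$
We output the heaviest recorded set. Its original weight is at least
$$
(1-\delta)(1-2\delta)(1-\sqrt{5\delta})/\rho(k,\Delta)
$$
times the optimum. Since $\rho(k,\Delta)<k/2$, a sufficiently large $r$, depending only on $k$ and
$\varepsilon$, gives the ratio $\rho(k,\Delta)+\varepsilon$.
\end{proof}

Taking $k=\Delta$, we obtain our main result.

\begin{corollary}\label{cor:degree}
For every $\Delta\ge3$ and $\varepsilon>0$, {\sc maximum weight independent set} in graphs of maximum
degree at most $\Delta$ has a deterministic polynomial-time algorithm with ratio
$(\Delta+2)/4+\varepsilon$.
\end{corollary}

The running time in Theorem~\ref{thm:main} is polynomial even when $\Delta$ is not fixed. This gives the
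ratio proposed by Thiery and Ward \cite{TW23}, up to $\varepsilon$. For $k=3$ and for sufficiently large
$k$, the following statement is already contained in \cite{WYY26} and \cite{HM26}, respectively.

\begin{corollary}\label{cor:claw}
For every $k\ge3$ and $\varepsilon>0$, {\sc maximum weight independent set} in $K_{1,k+1}$-free graphs
has a deterministic polynomial-time algorithm with ratio $k/2+\varepsilon$.
\end{corollary}

A {\it vertex cover} is the complement of an independent set. Hochbaum \cite{Hoc83} showed how to find a
vertex cover of weight at most $2-2/\Delta$ times the minimum. Her argument, combined with
Corollary~\ref{cor:degree}, gives the following.

\begin{corollary}\label{cor:cover}
For every $\Delta\ge3$ and $\varepsilon>0$, in a weighted graph of maximum degree at most $\Delta$ one
can find in polynomial time a vertex cover of weight at most $2-4/(\Delta+2)+\varepsilon$ times the
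minimum.
\end{corollary}

\begin{proof}
Let $\tau(G)$ be the minimum weight of a vertex cover of $G$. By the theorem of Nemhauser and Trotter
\cite{NT75}, one can find in polynomial time disjoint sets $C$ and $U$ with the following properties:
the union of $C$ and any vertex cover of $G[U]$ is a vertex cover of $G$, and $\tau'=\tau(G[U])$
satisfies $\tau(G)=w(C)+\tau'$ and $\tau'\ge w(U)/2$. The maximum weight of an independent set in
$G[U]$ is then $\alpha'=w(U)-\tau'\le\tau'$. Let $q'=4/(\Delta+2)-\varepsilon$. By
Corollary~\ref{cor:degree}, we can find an independent set $I$ in $G[U]$ with $w(I)\ge q'\alpha'$. The
vertex cover $C\cup(U\setminus I)$ has weight at most $w(C)+\tau'+(1-q')\alpha'\le(2-q')\tau(G)$.
\end{proof}

\section{Conclusion}
\label{sec:con}

We have shown that augmenting graphs of bounded size, applied to a family of independent sets, give the
ratio $(\Delta+2)/4+\varepsilon$ for {\sc maximum weight independent set} in graphs of maximum degree
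$\Delta$. This narrows the gap between the weighted and the unweighted problem, but does not close it.
We do not know whether the ratio $(\Delta+3)/5+\varepsilon$ can be achieved with weights, even for cubic
graphs. The estimate in Theorem~\ref{thm:rates} holds with equality when $k=\Delta$, all $x_v$ equal
$1/2$, each vertex lies in $A$ with probability $2/(\Delta+2)$, and each vertex outside $A$ has exactly
two neighbours in $A$. An improvement along the present lines would have to deal with such families.

A second question concerns the running time. Our algorithm examines augmenting graphs with up to
$k^{2r}$ new vertices, where $r$ is of order $k^2/\varepsilon^2$, so it is far from practical. Can the
ratio $5/4+\varepsilon$ for cubic graphs be attained in time polynomial in both $n$ and
$1/\varepsilon$, and without the ellipsoid method?

\end{document}
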